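\documentclass[12pt, leqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[subsection]{{\bf Lemma}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}

\begin{document}
\title[Hypergeometric polynomials and two logarithms]
{Factors of hypergeometric polynomials and linear forms in two logarithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $n$ and $d$ be positive integers and write $(q)_j=q(q+1)\cdots(q+j-1)$.
For $q\in d^{-1}\Z$ with $(q)_n\ne0$, the polynomials $\sum_{j=0}^n a_jx^j/(q)_j$
are, after scaling, the generalized Hermite--Laguerre polynomials of Laishram and
Shorey \cite{LS}. We take a further parameter $b\in d^{-1}\Z$ and consider
\begin{align*}
F_{n,q,b}(x)=\sum_{j=0}^n(-1)^j\binom nj\frac{(b)_j}{(q)_j}\,x^j .
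\end{align*}
This is a multiple of the Jacobi polynomial $P_n^{(q-1,\,b-q-n)}(1-2x)$. It is a
truncated binomial expansion when $q=-n$, and $F_{n,q,b}(x/b)$ tends to a multiple of
the Laguerre polynomial $L_n^{(q-1)}(x)$ as $b\to\infty$.

Schur's method excludes factors by means of a prime dividing $d^n(q)_n$ but not
$a_0a_n$. When $b$ is unrestricted there may be no such prime. A factor then gives a
solution of a binomial Thue equation whose coefficients are at least exponentially
large in the degree. This is where the known estimates for linear forms in logarithms
become trivial. We prove the following two results, in which $\|\cdot\|$ denotes
the distance to the nearest integer.

\begin{theorem}\label{jac}
Let $d,K\ge1$ be integers and let $\delta,A>0$. For all but $O(X/(\log X)^{A})$
integers $n\le X$ the following holds. If $q,b\in d^{-1}\Z$ satisfy
\begin{align*}
|q|\le n,\qquad (q)_n\ne0,\qquad |b|\ge\exp(n^{1+\delta}),
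\end{align*}
then $F_{n,q,b}$ has no factor in $\Q[x]$ of degree between $1$ and $K$.
\end{theorem}

\begin{theorem}\label{thue}
Let $C\ge3$ and $0<\ep<1$. There is a number $k_0=k_0(C,\ep)$ such that the following
assertions hold, all variables being positive integers.
\begin{enumerate}
\item[$(i)$] If $k\ge k_0$, $\max(x,y)\ge k_0$, $\max(u,v)\le C^k$ and $ux^k\ne vy^k$, then
\begin{align*}
|ux^k-vy^k|\ge\max(ux^k,vy^k)^{1-\ep}.
\end{align*}
\item[$(ii)$] If $k\ge k_0$, $\gcd(r,s)=1$ and $2\le s<r\le Cs$, then
$\|(r/s)^k\|>s^{-\ep k}$.
\item[$(iii)$] If $m,n\ge k_0$, $x,y\ge 2$, $x^m\ne y^n$ and $\max(x^m,y^n)\le C^{mn}$, then
\begin{align*}
|x^m-y^n|\ge\max(x^m,y^n)^{1-\ep}.
\end{align*}
\end{enumerate}
\end{theorem}

Laishram and Shorey \cite{LS} treated $d=2,3$ when $a_0a_n$ has no prime factor above $3$.
For Jacobi polynomials with fixed parameters, see Deng \cite{De}, who proved the
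irreducibility conjecture for Legendre polynomials, and Nguyen-Dang \cite{ND}.
For truncated binomial expansions, Khanduja, Khassa and Laishram \cite{KKL} proved
irreducibility when $2n\le -b<(n+1)^3$. Filaseta, Kumchev and Pasechnik \cite{FKP}
introduced the reduction to Thue equations and deduced irreducibility for fixed $n\ge3$
and large $-b$; see also \cite{CHS}. The general bounds for Thue equations limit $\log|b|$
only by an exponential function of a power of $n$. Theorem \ref{jac} has $n^{1+\delta}$
in its place, and it applies to almost all prime degrees as well. It falls short of an
irreducibility theorem, since it says nothing about factors of unbounded degree, about
smaller $b$, or about the exceptional $n$.

The point of Theorem \ref{thue} is that $C$ is arbitrary. Baker's method gives $(i)$ and
$(iii)$ when $C$ is replaced by a number sufficiently close to $1$; see \cite{Mi} for the
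equation $ux^k-vy^k=c$. Mahler \cite{Ma} proved $(ii)$ with $k_0$ depending on $r/s$, and
Bennett \cite{Be} made this effective for a dense set of rationals. Part $(ii)$ says that
Mahler's theorem is uniform on bounded intervals.

Both theorems rest on an improvement of the estimate for two logarithms, which is our main
result. Let $\al_1,\al_2$ be non-zero elements of a number field of degree at most $D$,
with any determinations of their logarithms. Let $b_1,b_2$ be positive integers, let $h$ be
the absolute logarithmic height, and put
\begin{gather*}
\Lambda=b_2\log\al_2-b_1\log\al_1,\qquad
\log A_i\ge\max\{h(\al_i),|\log\al_i|,1\},\\
B'=\max\Bigl\{3,\ \frac{b_1}{\log A_2}+\frac{b_2}{\log A_1}\Bigr\}.
\end{gather*}

\begin{theorem}\label{two}
For every $D\ge1$ and $\ep>0$ there is a number $A_0$ such that, if
$\min(A_1,A_2)\ge A_0$ and $\Lambda\ne0$, then
\begin{align}\label{new}
\log|\Lambda|>-\ep\,\log A_1\log A_2\,(\log B')^2 .
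\end{align}
\end{theorem}

The estimate of Laurent, Mignotte and Nesterenko \cite{LMN} has the shape \eqref{new} with a
fixed constant in place of $\ep$. Waldschmidt \cite[Theorem 9.1]{Wa} (see also
\cite[Theorem 1.1]{Bu}) showed that
\begin{align}\label{old}
\log|\Lambda|>-C_0(D)\log A_1\log A_2\log B'\qquad(\Lambda\ne0).
\end{align}
So the content of Theorem \ref{two} is that, for bounded $B'$, the product
$\log A_1\log A_2$ in these estimates can be replaced by $o(\log A_1\log A_2)$. Both $A_i$
have to be large, as the example $\Lambda=k\log2-\log(2^k+1)$ shows. The numbers $A_0$ and $k_0$ are not
effective. A different ineffective improvement, in the dependence on the coefficients, is
given in \cite{Ch}.

The proof combines two old ideas. One is Thue's comparison of two hypothetical
approximations, applied to roots of rationals in \cite{BM} and \cite{Bo}. The other is
Shorey's discovery \cite{Sh} that the estimates improve for numbers close to $1$, which he
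produced by the box principle. We apply the box principle to counterexamples with unrelated
exponents $b_2$. Among infinitely many of them, two have nearly the same value of
$\al_1^{1/b_2}$, and the quotient of these values is a number of bounded height very close to
$1$. Its large degree is paid for by the smallness of the two linear forms. The box principle
is also combined with determinants, for a single $abc$ triple, in recent work of Zhang and
Pasten; see \cite{Pa}.

Section 2 collects the tools. In Section 3 we prove an effective gap principle
(Lemma \ref{gap}) and deduce Theorem \ref{two}. In Section 4 we combine the gap principle with
Newton polygons to obtain Theorem \ref{jac}, and we derive Theorem \ref{thue}.
We write $\nu=\nu_p$ for the $p$-adic valuation. The Newton polygon of $\sum f_jx^j$ will mean the
lower convex hull of the points $(j,\nu(f_j))$, so that its slopes are the valuations of the
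reciprocals of the zeros.

\section{Preliminaries for Theorem \ref{two}}

The first lemma is standard; see \cite[Chapter 3]{Wa}. The length of a polynomial is the sum of
the absolute values of its coefficients.

\begin{lemma}\label{liou}
\begin{enumerate}
\item[$(i)$] If $\gamma\neq0$ is algebraic of degree at most $D$, then $\log|\gamma|\ge-Dh(\gamma)$.
\item[$(ii)$] If $P\in\Z[X_0,X_1,X_2]$ has length at most $\ell$ and degree at most $d_i$ in
$X_i$, and $z_0,z_1,z_2$ are algebraic, then
$h(P(z_0,z_1,z_2))\le\log\ell+\sum d_ih(z_i)$.
\end{enumerate}
\end{lemma}

The next result is Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph}, without
multiplicities, for the group $G=\C^3\times\C^*$ embedded in $(\mathbb P^1)^4$.

\begin{lemma}\label{zero}
There is an absolute constant $c_0\ge1$ with the following property. Let $S\subset G$ be a finite
set containing the neutral element, and let $L_0,L_1,L_2$ be positive integers. Suppose that a
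non-zero polynomial in $X_0,X_1,X_2,Y$, of degree at most $L_i$ in $X_i$ and at most $15$ in $Y$,
vanishes at every sum in $G$ of four elements of $S$. Then there is a subgroup $H\ne G$ of the form
$V\times\{1\}$ or $V\times\C^*$, with $V$ a linear subspace of $\C^3$, such that $S$ meets at most
\begin{align*}
c_0\prod_{i\notin I}L_i
\end{align*}
cosets of $H$. Here $I$ is any subset of $\{0,1,2\}$ for which the projection $V\to\C^I$ is bijective.
\end{lemma}

Indeed, Philippon bounds the number of cosets by the quotient of the Hilbert--Samuel forms of
$G$ and $H$. The first is a constant multiple of $L_0L_1L_2$ and the second is at least
$\prod_{i\in I}L_i$.

\begin{lemma}\label{cone}
Let $\Gamma$ be a lattice in $\mathbb R^3$ and $\phi$ a linear form with $\phi(\Gamma)=\Z$. Let
$\mathcal B$ be a convex body of volume $M\det\Gamma$, and let $w$ be the length of the interval
$\phi(\mathcal B)$. If a level set of $\phi$ contains $s\ge6$ points of $\Gamma\cap\mathcal B$, not all
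collinear, then $sw\le9M$.
\end{lemma}

\begin{proof}
We may suppose that $\Gamma=\Z^3$ and that $\phi$ is the last coordinate. By Pick's theorem the convex
hull of the $s$ points has area at least $(s-2)/2\ge s/3$. Joining it to a highest and a lowest point
of $\mathcal B$ gives a subset of $\mathcal B$ of volume at least $sw/9$.
\end{proof}

\section{Proof of Theorem \ref{two}}

Let $D\ge1$, $0<\ep\le1$ and $T\ge1$. By a \emph{$(D,\ep,T)$-system} we mean a tuple
$(k,t,W,\xi,\eta)$, with $k\ge1$ and $t$ integers, $W>0$ and $\xi,\eta\in\C$, such that
\begin{enumerate}
\item[(S1)] $e^{k\eta}$ and $e^{\xi+t\eta}$ lie in a number field of degree at most $D$, and
$e^{k\eta}$ is not a root of unity;
\item[(S2)] $h(e^{\xi})\le T$ and $h(e^{k\eta})\le W$;
\item[(S3)] $|\eta|\le e^{-\ep W}$.
\end{enumerate}
For example, if a rational $\beta$ is very close to $\al^{1/k}$ with $\al$ rational, one takes
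$t=1$, $e^\xi=\al^{1/k}$ and $e^\eta=\beta\al^{-1/k}$. We put
\begin{align*}
U=600D^2,\qquad \kappa=3U/\ep,\qquad c=c(D,\ep)=3c_0\kappa^3 .
\end{align*}

\begin{lemma}\label{gap}
Let $(k_i,t_i,W_i,\xi_i,\eta_i)$, $i=1,2$, be $(D,\ep,T)$-systems with
\begin{align}\label{hyp}
k_i\ge c\gcd(k_i,t_i),\qquad W_i\ge cTk_i,\qquad |\xi_1-\xi_2|\le e^{-cT}.
\end{align}
Then $W_2\le cW_1$, and there are integers $m_1,m_2$ with $0<|m_i|\le c$ such that
\begin{align}\label{rel}
\Bigl\|\frac{m_1t_1}{k_1}+\frac{m_2t_2}{k_2}\Bigr\|\le\frac{cT}{W_1}.
\end{align}
\end{lemma}

We prove this in 3(a) and 3(b). Put
\begin{gather*}
z_0=e^{\xi_1-\xi_2},\qquad z_1=e^{\eta_1},\qquad z_2=e^{-\eta_2},\\
\Gamma=\{x\in\Z^3:\ x_i\equiv t_ix_0 \ ({\rm mod}\ k_i)\ {\rm for}\ i=1,2\}.
\end{gather*}
The lattice $\Gamma$ has determinant $k_1k_2$. By (S1), the numbers
\begin{align*}
z^x:=z_0^{x_0}z_1^{x_1}z_2^{x_2}=e^{x_0\xi_1+x_1\eta_1}/e^{x_0\xi_2+x_2\eta_2}\qquad(x\in\Gamma)
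\end{align*}
all lie in one number field of degree at most $D^2$.

Let $N$ be sufficiently large in terms of the two systems. Implied constants in 3(a) and 3(b) may
depend on the systems but not on $N$. For $i=1,2$ put
\begin{align*}
R_0=\frac NT,\quad R_i=\frac{k_iN}{W_i},\qquad
L_0=\Bigl\lceil\frac{2UN}{cT}\Bigr\rceil,\quad L_i=\Bigl\lceil\frac{2UN}{\ep W_i}\Bigr\rceil .
\end{align*}
Then $R_0,R_1,R_2\le N$, and
\begin{align}\label{par}
\sum_{i=0}^2R_ih(z_i)\le4N,\qquad L_0\le\frac{\kappa N}{cT},\qquad
L_1\le\frac{\kappa N}{W_1},\qquad L_2\le\frac{\kappa N}{W_2}.
\end{align}
Let $\mathcal B=\prod_{i=0}^2[0,R_i]$, $\Sigma=\Gamma\cap\mathcal B$ and $\Sigma'=\Gamma\cap4\mathcal B$.
The volume of $\mathcal B$ is $M\det\Gamma$, where $M=N^3/(TW_1W_2)$. Hence $|\Sigma|\ge M/2$.

\section*{3(a). The determinant}

We use Laurent's method of interpolation determinants \cite{La}. For triples $x,j$ write
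$\binom xj=\prod_i\binom{x_i}{j_i}$. Consider the matrix with entries
\begin{align*}
\binom xjz^{lx},
\end{align*}
whose columns are indexed by $x\in\Sigma'$ and whose rows are indexed by $(j,l)$ with $0\le j_i<L_i$
and $0\le l\le15$. It has $L=16L_0L_1L_2$ rows. We claim that its rank is less than $L$.

Suppose that some $L\times L$ minor $\Delta$ is not zero. Since $\binom xj\le2^{12N}$, the number $\Delta$ is the value at
$(z_0,z_1,z_2)$ of an integer polynomial of length at most $L!\,2^{12NL}$ and of degree at most $60LR_i$ in
the $i$th variable. By Lemma \ref{liou}$(ii)$ and \eqref{par} we have $h(\Delta)\le250NL$. As $\Delta$ has degree at
most $D^2$, we get
\begin{align}\label{low}
\log|\Delta|\ge-250D^2NL .
\end{align}

For an upper bound, put $\delta_0=e^{-cT/2}$ and $\delta_i=e^{-\ep W_i/2}$ for $i=1,2$. These numbers are
less than $1/30$. Since $|e^{lu}-1|\le30|u|$ for $|u|\le1/15$ and $0\le l\le15$, we see from (S3) and \eqref{hyp} that
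\begin{align}\label{del}
|z_i^l-1|\le\delta_i,\qquad \delta_i^{L_i}\le e^{-UN}\qquad(i=0,1,2).
\end{align}
The binomial theorem gives
\begin{align*}
\binom xjz^{lx}=\sum_m E(j,l;m)\binom xm,\qquad
E(j,l;m)=\prod_{i=0}^2\binom{m_i}{j_i}z_i^{lj_i}(z_i^l-1)^{m_i-j_i}.
\end{align*}
Here $m$ runs over $\Z^3\cap4\mathcal B$, and $E(j,l;m)=0$ unless $m_i\ge j_i$ for all $i$.
By \eqref{del} we always have $|E(j,l;m)|\le2^{24N}$, and
\begin{align}\label{small}
|E(j,l;m)|\le2^{24N}e^{-UN}\qquad\text{if } m_i\ge2L_i \text{ for some } i .
\end{align}
At most $8L_0L_1L_2=L/2$ triples $m$ fail the condition in \eqref{small}. Expand $\Delta$ by the
Cauchy--Binet formula. There are at most $(5N)^{3L}$ terms. Each involves $L$ distinct triples $m$, at
least half of which satisfy \eqref{small}. Therefore
\begin{align*}
|\Delta|\le(5N)^{3L}(L!)^2\,2^{36NL}e^{-UNL/2}\le\exp\bigl((26-300D^2)NL\bigr).
\end{align*}
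This contradicts \eqref{low}, and the claim follows.

\section*{3(b). Proof of Lemma \ref{gap}}

A linear relation between the rows gives a non-zero polynomial, of degree less than $L_i$ in $X_i$ and at
most $15$ in $Y$, which vanishes at $(x,z^x)$ for all $x\in\Sigma'$. We apply Lemma \ref{zero} with
$S=\{(x,z^x):x\in\Sigma\}$ and obtain $H$ and $V$.

If $V=\C^3$, then $H=\C^3\times\{1\}$, so $z^x$ takes at most $c_0$ values on $\Sigma$. But it takes the
distinct values $e^{sk_1\eta_1}$ for $0\le s\le N/W_1$. Thus $\dim V\le2$. Let $\sigma$ be the number of
cosets of $V$ which meet $\Sigma$. For every $I$ as in Lemma \ref{zero} we have
\begin{align}\label{sig}
\sigma\le c_0\prod_{i\notin I}L_i .
\end{align}

Let $\dim V=0$. Then \eqref{par} and \eqref{sig} give $M/2\le c_0\kappa^3M/c=M/3$, which is false.

Let $\dim V=1$. Then $\sigma=O(N^2)$, so $V\cap\Gamma$ is generated by a vector $x\ne0$. A coset of $V$
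contains at most $\mu=1+\min_{x_i\ne0}R_i/|x_i|$ points of $\Sigma$. Taking $I=\{j\}$ we get
\begin{align}\label{line}
M/2\le c_0\,\mu\,L_0L_1L_2/L_j\qquad\text{whenever } x_j\ne0 .
\end{align}
Suppose that $x_0=0$, and choose $j\in\{1,2\}$ with $x_j\ne0$. Then $k_j\mid x_j$, so $\mu\le2N/W_j$, and
\eqref{line} gives the false inequality $M/2\le2c_0\kappa^2M/c$. Hence $x_0\ne0$. Now \eqref{line} with $j=0$
gives $\mu\ge N/(2c_0\kappa^2T)$, and so $|x_i|\le3c_0\kappa^2TR_i/N$ for every $i$. By \eqref{hyp} this means that
\begin{align*}
|x_0|\le3c_0\kappa^2<c,\qquad |x_1|\le3c_0\kappa^2Tk_1/W_1<1 .
\end{align*}
Thus $x_1=0$ and $k_1\mid t_1x_0$. This forces $|x_0|\ge k_1/\gcd(k_1,t_1)\ge c$, a contradiction.

Therefore $\dim V=2$ and $\sigma=O(N)$. Some coset of $V$ contains at least $M/(2\sigma)\gg N^2$ points of
$\Sigma$. They are not collinear, since a line contains at most $N+1$ points of $\Sigma$. So $V$ is the kernel
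of a linear form $\phi$ with $\phi(\Gamma)=\Z$. For some integers $m_0,m_1,m_2$ we have
\begin{align*}
\phi(x)=m_0x_0+\sum_{i=1}^2m_i\frac{x_i-t_ix_0}{k_i}=\phi_0x_0+\frac{m_1}{k_1}x_1+\frac{m_2}{k_2}x_2,
\end{align*}
where $\phi_0=m_0-m_1t_1/k_1-m_2t_2/k_2$. If $x_j$ occurs in $\phi$, we may take for $I$ the complement of
$\{j\}$. Lemma \ref{cone} and \eqref{sig} then give
\begin{align}\label{width}
N\Bigl(\frac{|\phi_0|}T+\frac{|m_1|}{W_1}+\frac{|m_2|}{W_2}\Bigr)\le18\sigma\le18c_0L_j .
\end{align}
Put $c_1=18c_0\kappa$, so that $c_1<c$. If $m_1=m_2=0$, then $\phi_0=\pm1$, and \eqref{width} with $j=0$ gives
$1\le c_1/c$. So $m_1,m_2$ are not both zero, and
\begin{align}\label{fin}
\frac{|\phi_0|}T+\frac{|m_1|}{W_1}+\frac{|m_2|}{W_2}\le\frac{c_1}{W_j}
\qquad\text{for } j\in\{1,2\} \text{ with } m_j\ne0 .
\end{align}
In particular $|m_1|,|m_2|\le c_1$. If only one of them, say $m_j$, is non-zero, then
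$\|m_jt_j/k_j\|\le c_1T/W_j<1/k_j$. This gives $k_j\mid m_jt_j$ and hence $|m_j|\ge c$, which is impossible. So both are
non-zero. Now \eqref{fin} with $j=1$ gives \eqref{rel}, and with $j=2$ it gives $W_2\le c_1W_1$. \qed

\section*{3(c). Completion of the proof of Theorem \ref{two}}

We may assume that $\ep\le1$. Write $a_i=\log A_i$ and suppose that \eqref{new} fails along a sequence with
$\Lambda\ne0$ and $\min(a_1,a_2)\to\infty$. By \eqref{old} we have $B'\le C$ along the sequence, for some
$C=C(D,\ep)$. After dividing $b_1$ and $b_2$ by their greatest common divisor we still have
\begin{align}\label{bad}
0<|\Lambda|\le e^{-\ep a_1a_2},\qquad b_1\le Ca_2,\qquad b_2\le Ca_1 .
\end{align}
By symmetry we may suppose that $b_1a_1\le b_2a_2$. Far enough along the sequence $e^\Lambda$ is not a root of
unity, because roots of unity of degree at most $D$ have bounded order. Lemma \ref{liou}, applied to
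$e^\Lambda-1$, then gives
\begin{align*}
\ep a_1a_2\le D(b_1a_1+b_2a_2)+(D+1)\log2\le3Db_2a_2 .
\end{align*}
Thus $a_1\le Tb_2$ with $T=3D/\ep$. Choose $t$ with $tb_1\equiv1\ ({\rm mod}\ b_2)$ and put
\begin{align*}
k=b_2,\qquad W=2b_2a_2,\qquad \xi=\frac{\log\al_1}{k},\qquad \eta=\frac\Lambda k .
\end{align*}
Then $e^{k\eta}=\al_2^{b_2}\al_1^{-b_1}$ and $e^{\xi+t\eta}=\al_2^t\al_1^{(1-tb_1)/k}$. Also $W\le2Ca_1a_2$ by
\eqref{bad}. So we have a $(D,\ep/(2C),T)$-system with $\gcd(k,t)=1$ and $|\xi|\le T$.

Along the sequence, $k\ge a_1/T$ and $W/k=2a_2$ tend to infinity. We pass to a subsequence on which $\xi$
converges. Any two sufficiently late members satisfy \eqref{hyp} with $c=c(D,\ep/(2C))$. Fixing the first and
taking the second with $W_2>cW_1$, we contradict Lemma \ref{gap}. \qed

\section{Proof of Theorems \ref{jac} and \ref{thue}}

Let $d,K,\delta,A$ be as in Theorem \ref{jac}. Implied constants may depend on them. We denote by
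$\mathcal P(n)$ the set of primes $p$ such that $r\le K\nu_p(n-r)$ for some $r$ with $1\le r<n$.

\begin{lemma}\label{newton}
Let $q,b\in d^{-1}\Z$ with $|q|\le n$, $(q)_n\ne0$ and $|b|>n$. Suppose that $F_{n,q,b}$ has a factor of
degree $j$ with $1\le j\le K$, and put $k=n/\gcd(n,j)$. Then
\begin{align*}
|b|=u\,x^k\prod_{p\in\mathcal P(n)\ {\rm or}\ p\mid d}p^{e_p}
\end{align*}
with integers $e_p$ and positive integers $u,x$ such that $u\le e^{5dn}$.
\end{lemma}

\begin{proof}
Let $p\nmid d$ and $p\notin\mathcal P(n)$. Put $e=\nu(b)$, and let $\lambda$ be the largest integer with
$p^\lambda\le2dn$. We show that $e$ is congruent modulo $k$ to an integer $e'$ with $0\le e'\le\min(e,2\lambda)$.
This suffices, since ${\rm lcm}(1,\ldots,2dn)^2\le e^{5dn}$.

We may suppose that $e>2\lambda$. Then $\nu(b+i)=\nu(i)$ for $1\le i<n$. Hence the coefficient $f_i$ of $x^i$ in
$F_{n,q,b}$ satisfies
\begin{align*}
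\nu(f_i)=e+\nu\binom ni-\nu(i)-\nu\Bigl(\frac{(q)_i}{i!}\Bigr)\qquad(1\le i\le n).
\end{align*}
Counting multiples of each power of $p$ shows that $0\le\nu((q)_i/i!)\le\lambda$. So
$\nu(f_i)\ge e-2\lambda>0$ for $i\ge1$, and $\nu(f_n)\le e$. As $f_0=1$, all slopes of the Newton polygon are
positive. For $1\le r<n$ we have
\begin{align}\label{last}
\nu(f_n)-\nu(f_{n-r})=\nu(n-r)-\nu(n)-\nu\Bigl(\frac{(q+n-r)_r}{r!}\Bigr)\le\nu(n-r).
\end{align}
The $j$ slopes belonging to the zeros of the factor add up to a positive integer, so the last edge has slope
at least $1/K$. If this edge began at $n-r$ with $1\le r<n$, then \eqref{last} would give $p\in\mathcal P(n)$.
Thus the polygon has a single edge, and $j\nu(f_n)/n$ is an integer. Hence $k\mid\nu(f_n)$, and we take
$e'=e-\nu(f_n)$.
\end{proof}

The exponents $e_p$ are not under control. We reduce them by Dirichlet's theorem, as is done in
\cite{Bo} and \cite{BB}.

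\begin{lemma}\label{dir}
Let $0<\gamma<1$. All but $O_\gamma(X/(\log X)^A)$ integers $n\in(X,2X]$ have the following property. For any
real numbers $\tau_p$ there is an integer $t$ with $1\le t\le\sqrt{\log X}$ and
\begin{align}\label{mass}
\sum_{p\in\mathcal P(n)}\|t\tau_p\|\log p\le\gamma\log X .
\end{align}
\end{lemma}

\begin{proof}
Let $X$ be large and put $R=2K\log X$. If $p\in\mathcal P(n)$, then either $p^2\mid n-r$ for some $1\le r\le R$, or
$p\mid(n-1)\cdots(n-K)$.

Consider the primes of the first kind, and put $y_0=\frac\gamma8\log X$ and $y_1=(\log X)^{A+1}$. Those up to $y_0$
contribute at most $\frac\gamma4\log X$ to \eqref{mass}. At most $2XR\sum_{p>y_1}p^{-2}\ll X/(\log X)^A$ integers
$n$ have one exceeding $y_1$. Let $J=\lceil\log\log X\rceil$. Since $y_1^{2J}\le X$, the number of $n$ having at
least $J$ of them in $(y_0,y_1]$ is at most
\begin{align*}
\frac{2X}{J!}\Bigl(\sum_{p>y_0}\frac R{p^2}\Bigr)^J\ll_\gamma\frac X{(\log X)^A}.
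\end{align*}
For the remaining $n$, the primes of the first kind above $y_0$ contribute at most $J\log y_1=o(\log X)$.

For the second kind put $Q=\lceil8K/\gamma\rceil$, $v=(\log\log X)/(4K\log Q)$ and $z=X^{1/v}$. At most $2Kv$
of these primes exceed $z$. By Dirichlet's theorem there is a positive integer $t\le Q^{2Kv}=\sqrt{\log X}$ with
$\|t\tau_p\|\le1/Q$ for all of them. They then contribute at most $K\log(2X)/Q\le\frac\gamma4\log X$.

The primes up to $z$ contribute at most $\frac\gamma4\log X$, unless one of $n-1,\ldots,n-K$ has a divisor
$m>X^{\gamma/(4K)}$ with no prime factor above $z$. Put $\theta=B/\log z$ with $B$ fixed. By Rankin's method the
number of such $n$ is at most
\begin{align*}
2KX\sum_m\frac1m\le2KX^{1-\theta\gamma/(4K)}\prod_{p\le z}(1-p^{\theta-1})^{-1}
\ll_B Xe^{-B\gamma v/(4K)}\log X .
\end{align*}
This is $O_\gamma(X/(\log X)^A)$ if $B$ is large enough. Adding the contributions gives \eqref{mass}.
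\end{proof}

\begin{proof}[Proof of Theorem \ref{jac}]
We may assume that $\delta<1$. Let $c=c(1,\frac12)$, $\gamma=\delta/(8c)$ and $T=2\gamma\log X$, so that
$e^{-cT}=X^{-\delta/4}$. Let $X$ be large, and let $\mathcal E$ be the set of $n\in(X,2X]$ which have the property in
Lemma \ref{dir} but for which the assertion of the theorem fails. It suffices to prove that
$|\mathcal E|\le2X^{1-\delta/6}$.

Let $n\in\mathcal E$. Choose $q$ and $b$ as in the theorem such that $F_{n,q,b}$ has a factor of degree $j\le K$.
Put $g=\gcd(n,j)$ and $k=n/g$. Pfaff's identity
\begin{align*}
F_{n,q,b}(x)=(1-x)^nF_{n,q,q-b}\Bigl(\frac x{x-1}\Bigr)
\end{align*}
relates two polynomials of exact degree $n$, so $F_{n,q,q-b}$ also has a factor of degree $j$. Applying
Lemma \ref{newton} to $b$ and to $q-b$, we get
\begin{align*}
y:=1-\frac qb=\al\beta^k\prod_{p\in\mathcal P(n)\ {\rm or}\ p\mid d}p^{e_p}
\end{align*}
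with integers $e_p$ and positive rationals $\al,\beta$ such that $h(\al)\le5dn$. Take $t$ from Lemma \ref{dir}
with $\tau_p=e_p/k$, and let $e_p'$ be an integer nearest to $te_p/k$. Put
\begin{align*}
W=\log(2d|b|),\qquad \eta=\frac{\log y}k,\qquad
\xi=-\frac tk\log\al-\sum_p\Bigl(\frac{te_p}k-e_p'\Bigr)\log p .
\end{align*}
Then $e^{k\eta}=y\ne1$ and $e^{\xi+t\eta}=\beta^t\prod p^{e_p'}$ are positive rationals. Further
$h(y)\le W$, $|\eta|\le2n/|b|\le e^{-W/2}$, and
\begin{align*}
\max\{|\xi|,h(e^\xi)\}\le5dKt+\log d+\gamma\log X\le T .
\end{align*}
So $(k,t,W,\xi,\eta)$ is a $(1,\frac12,T)$-system. It satisfies $k\ge X/K\ge ct$ and $W\ge n^{1+\delta}\ge cTk$.

We divide $\mathcal E$ into classes according to the values of $g$ and $t$, the position of $n$ among intervals of
length $X/(2c)$, and the position of $\xi$ among intervals of length $X^{-\delta/4}$. There are at most
$X^{\delta/3}$ classes. If $n_1$ and $n_2$ lie in the same class, then \eqref{hyp} holds, and Lemma \ref{gap} gives
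\begin{align*}
\Bigl\|gt\Bigl(\frac{m_1}{n_1}+\frac{m_2}{n_2}\Bigr)\Bigr\|\le\frac{cT}{X^{1+\delta}},\qquad 0<|m_i|\le c .
\end{align*}
The number inside the norm is less than $\frac12$ in absolute value. Hence
\begin{align*}
|(m_1+m_2)n_1+m_1(n_2-n_1)|\le4cTX^{1-\delta}\le X^{1-\delta/2}.
\end{align*}
Since $|m_1(n_2-n_1)|\le X/2$, this forces $m_1+m_2=0$, and then $|n_2-n_1|\le X^{1-\delta/2}$. So each class has
at most $2X^{1-\delta/2}$ members, and the bound for $|\mathcal E|$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thue}]
For positive $P,Q$ we have
\begin{align*}
|P-Q|\ge\tfrac12\max(P,Q)\min\{1,|\log(P/Q)|\}.
\end{align*}
Thus in $(i)$ and $(iii)$ it is enough to show that $\log|\Lambda|\ge-\ep Z/2$, where $P,Q$ are the two numbers
compared, $\Lambda=\pm\log(P/Q)$ and $Z=\log\max(P,Q)$.

For $(i)$ take $\al_1=v/u$, $\al_2=x/y$, $b_1=1$, $b_2=k$, $A_1=C^k$ and $A_2=\max(x,y)$. Then $B'=3$ and
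$\log A_1\log A_2\le Z\log C$. The assertion follows from Theorem \ref{two} with $\ep/(3\log C)$ in place of $\ep$.

For $(ii)$ let $v$ be an integer nearest to $(r/s)^k$. Then $1\le v\le(2C)^k$ and $r^k\ne vs^k$. If $r$ and $k$
exceed the constant given by $(i)$ for $2C$, we obtain
\begin{align*}
s^k\|(r/s)^k\|=|r^k-vs^k|\ge r^{(1-\ep)k}>s^{(1-\ep)k}.
\end{align*}
Only finitely many fractions $r/s$ remain. For each of them the inequality holds for all large $k$ by Mahler's
theorem \cite{Ma}, and we enlarge $k_0$ accordingly.

For $(iii)$ take $\al_1=x$, $\al_2=y$, $b_1=m$, $b_2=n$, $\log A_1=2Z/m$ and $\log A_2=2Z/n$. Put
$\rho=Z/(mn)$, so that $\rho\le\log C$. Then $\log A_1\log A_2=4\rho Z$ and $B'=\max(3,1/\rho)$. There is
$\rho_0=\rho_0(\ep)>0$ such that \eqref{old} gives the assertion when $\rho\le\rho_0$. When $\rho>\rho_0$, the
number $B'$ is bounded and $\log A_i\ge2\rho_0k_0$, so the assertion follows from Theorem \ref{two}.
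\end{proof}

\end{document}
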